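# Independent sets in graphs of given degree and clique number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $K_r$-free graph with $n$ vertices and average degree $d$ has an independent set of size at least
$$\Big(\frac12-o(1)\Big)\frac nd\cdot\frac{\log d}{\log r+2\log\log d},$$
uniformly in $r$. For $(\log d)^{\Omega(1)}\le r\le d$ this has the optimal order of magnitude, and it confirms in that range a bound proposed by Bansal, Gupta and Guruganesh. We deduce it from a lower bound on the number of independent sets. That bound is asymptotically sharp in the exponent when $\log\log d\ll\log r\ll\log d$.

We give two applications. The Erdős–Szekeres bound on the Ramsey number $R(\ell,k)$ can be improved by a factor superexponential in $\ell$ for all $3\le \ell\le k^{o(1)}$. The Lovász theta function approximates the independence number of graphs of maximum degree $\Delta$ within a factor $O(\Delta(\log\log\Delta)^2/\log^2\Delta)$.

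## 1. Introduction

Write $\alpha(G)$ for the independence number of a graph $G$ and $i(G)$ for its number of independent sets. Logarithms are natural, and $f\ll g$ means $f/g\to0$.

### 1.1 Previous results

Let $G$ have $n$ vertices and average degree $d$.

If $G$ is triangle-free, then $\alpha(G)\ge(1-o(1))\frac nd\log d$. This is Shearer's sharpening [22] of a theorem of Ajtai, Komlós and Szemerédi [2]. Cooper, Dutta and Mubayi [9] proved the counting version $\log i(G)\ge(\frac14-o(1))\frac nd\log^2d$. The sharp constant $\frac12$ is due to Davies, Jenssen, Perkins and Roberts [12] for maximum degree, and to Buys, van den Heuvel and Kang [7] for average degree.

Ajtai, Erdős, Komlós and Szemerédi [1] raised the corresponding problem for $K_r$-free graphs. Its counting version is discussed in [9]. The known bounds have the form $\alpha(G)=\Omega(\frac nd\,g)$, with $g$ as follows.

| Source | $g$ |
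|---|---|
| Ajtai, Erdős, Komlós and Szemerédi [1] | $\log\big((\log d)/r\big)$ |
| Shearer [23] | $\log d/(r\log\log d)$ |
| Bansal, Gupta and Guruganesh [6] | $\sqrt{\log d/\log r}$ |
| OpenAI [21] | $c_r\log d$ for some $c_r>0$ |
| Kang; another proof is in [11] | $(\log d)/r$ |

The result of [21] settled the conjecture of [1] for fixed $r$. See [11] for an account of it and of Kang's refinement.

The dependence on $r$ remained open. For $r\ge\log d$, only the square-root bound improves on Turán's theorem. Bansal, Gupta and Guruganesh suggested that the truth is $g=\log d/\log r$, and noted that this would be best possible for $r\ge\log d$. Alon [3] had proved such a bound under the much stronger hypothesis that every neighbourhood is $r$-colourable.

### 1.2 New results

**Theorem 1.** Let $r\ge3$, and let $G$ be a $K_r$-free graph with $n$ vertices and average degree at most $d$. Then
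$$\log i(G)\ge\Big(\frac12-o(1)\Big)\frac nd\cdot\frac{\log^2d}{\log r+2\log\log d}$$
and
$$\alpha(G)\ge\Big(\frac12-o(1)\Big)\frac nd\cdot\frac{\log d}{\log r+2\log\log d}.$$
Here $o(1)\to0$ as $d\to\infty$, uniformly in $r$ and $G$.

This improves the order of magnitude of every bound in the table whenever $\log\log d\ll r\le d^{o(1)}$. For $r=d^{\gamma}$ it improves $g=\gamma^{-1/2}$ to $g=\gamma^{-1}$.

Let $\mathsf a(d,r)$ and $\mathsf f(d,r)$ be the infima of $\alpha(G)/|V(G)|$ and $\log i(G)/|V(G)|$ over all $K_r$-free graphs of average degree at most $d$.

**Theorem 2.** Let $3\le r\le d$ be integers.

**(a)** If $\log\log d\ll\log r\ll\log d$, then
$$\mathsf f(d,r)=\Big(\frac12+o(1)\Big)\frac{\log^2d}{d\log r}.$$

**(b)** For all $3\le r\le d$,
$$\mathsf a(d,r)\le\frac2d\left\lceil\frac{2\log(2d)}{\log(r-1)}\right\rceil .$$
Consequently, for each fixed $\delta>0$ and all $(\log d)^\delta\le r\le d$,
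$$\mathsf a(d,r)=\Theta_\delta\Big(\frac{\log d}{d\log r}\Big).$$

Part (b) also shows that the constant $c_r$ in the fixed-$r$ theorem must be $O(1/\log r)$, even for arbitrarily large $d$.

We do not know how to remove the term $\log\log d$ from Theorem 1. The order of $\mathsf a(d,r)$ therefore remains open when $r\to\infty$ with $r=(\log d)^{o(1)}$. For $r\ll\log\log d$, Kang's bound is stronger than ours.

**Ramsey numbers.** Erdős and Szekeres [14] proved that $R(\ell,k)\le\binom{k+\ell-2}{\ell-1}$. The method of [2] improves this by a factor $(O(\ell)/\log k)^{\ell-2}$, which is useful for $\ell\ll\log k$. For larger $\ell$, the best known improvements are by a factor $e^{-\Theta(\ell)}$. These come from an approach of Rödl and from the work of Campos, Griffiths, Morris and Sahasrabudhe [8] and Gupta, Ndiaye, Norin and Wei [15]. See the survey [18].

**Theorem 3.** For all integers $3\le\ell\le k$,
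$$R(\ell,k)\le\left(\frac{45\log(\ell\log k)}{\log k}\right)^{\ell-2}\binom{k+\ell-2}{\ell-1}.$$

This improves the bounds just described by a factor superexponential in $\ell$ throughout the range $\log\log k\ll\ell\le k^{o(1)}$.

**The theta function.** For graphs of maximum degree $\Delta$, Bansal, Gupta and Guruganesh [6] proved that the Lovász theta function satisfies
$$\vartheta(G)/\alpha(G)=O\big(\Delta(\log\log\Delta/\log\Delta)^{3/2}\big).$$
They observed that their proposed independence bound would raise the exponent to $2$. That exponent was previously known only for stronger relaxations, obtained from semidefinite hierarchies [5].

**Theorem 4.** For sufficiently large $\Delta$, every graph of maximum degree at most $\Delta$ satisfies
$$\vartheta(G)\le O\Big(\frac{\Delta(\log\log\Delta)^2}{\log^2\Delta}\Big)\,\alpha(G).$$

Up to the factor $(\log\log\Delta)^2$, this matches the $\Omega(\Delta/\log^2\Delta)$ hardness of approximation that Austrin, Khot and Safra [4] proved under the Unique Games Conjecture.

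### 1.3 The main inequality

All our lower bounds follow from one inequality for the independence polynomial. Put
$$\beta(r,\Delta)=\log\big(10\,r\log^2(4\Delta)\big).$$

**Theorem 5.** Let $r\ge3$ be an integer and let $\Delta\ge2$ be real. Let $G=(V,E)$ be $K_r$-free with maximum degree at most $\Delta$, and let $\beta=\beta(r,\Delta)$. Then for all $\lambda\in(0,1]^V$ and $w\in[0,\infty)^V$,
$$\log\sum_{I\text{ independent}}\ \prod_{v\in I}(e^{\lambda_v}-1)\ \ge\ \sum_{v\in V}w_v\log\frac{e\lambda_v}{w_v}-\beta\sum_{uv\in E}w_uw_v .$$

Terms with $w_v=0$ are read as $0$.

**Idea of the proof.** We extend the inequality to a compact family of particle systems. In these systems an edge may repel with any strength, and a non-edge may repel weakly. We then study a system for which the extended inequality fails by the largest amount. Three facts about this system contradict one another.

- By Jensen's inequality, some edges repel strongly.
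- By a vertex-deletion argument, the strong edges form dense spots.
- By optimality in the interaction strengths and Turán's theorem, the strong edges have no dense spots.

The weak repulsion on non-edges is needed for the last fact, because it limits how much the particles can cluster.

Potentials like the right side of Theorem 5, and the deletion calculation at a maximizer, appear in work of Davies [10] and OpenAI [21]. They descend from the inductions of Shearer [22] and Martinsson and Steiner [17]. The new ingredient is to optimize over the interactions as well, including interactions that are absent from the original graph.

## 2. Proof of Theorem 5

Set
$$D=\log(4\Delta),\qquad \varepsilon=e^{1-\beta}=\frac{e}{10rD^2}.$$
Then $D>2$, $\beta>4$ and $\varepsilon<1/2$.

In this section, sums over $u,v$ or $(u,v)$ run over ordered pairs and include $u=v$. A vertex is regarded as non-adjacent to itself. We write $w(S)=\sum_{v\in S}w_v$.

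We use $K_r$-freeness only through the Motzkin–Straus form of Turán's theorem [19]: for every $z\in[0,\infty)^V$,
$$\Big(\sum_vz_v\Big)^2\le(r-1)\sum_{(u,v):\,uv\notin E}z_uz_v. \tag{1}$$

### 2.1 A family of particle systems

Call a symmetric array $\phi=(\phi_{uv})_{u,v\in V}$ *admissible* if
$$\phi_{uv}\in[0,1]\ \text{ for }uv\in E,\qquad \phi_{uv}\in[\tfrac12,1]\ \text{ for }uv\notin E.$$
Let $\lambda\in[0,1]^V$. Give each finite sequence $x=(x_1,\dots,x_m)$ of vertices, with repetitions allowed, the weight
$$\frac1{m!}\prod_{i}\lambda_{x_i}\prod_{i<j}\phi_{x_ix_j}.$$
Let $Z(\lambda,\phi)$ be the total weight of all sequences. The empty sequence has weight $1$, so $1\le Z\le e^{|V|}$. This series and its termwise first derivatives converge uniformly on the parameter domain.

Let $X$ be a random sequence, chosen with probability proportional to its weight. Let $N_u$ be the number of entries of $X$ equal to $u$. Define
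$$\mu_v=\mu_v(X)=\lambda_v\prod_i\phi_{vX_i}.$$
The first two identities below are cases of the standard Georgii–Nguyen–Zessin formula [20].

**Lemma 6.** For all $u,v\in V$,
$$\lambda_v\frac{\partial\log Z}{\partial\lambda_v}=\mathbb E\mu_v,\qquad \mathbb E[N_u\mu_v]=\phi_{uv}\,\mathbb E[\mu_u\mu_v]. \tag{2}$$
Treating $\phi_{uv}=\phi_{vu}$ as a single variable,
$$\frac{\partial\log Z}{\partial\phi_{uv}}=\begin{cases}\mathbb E[\mu_u\mu_v]&u\ne v,\\[2pt] \frac12\mathbb E[\mu_v^2]&u=v.\end{cases} \tag{3}$$

*Proof.* Appending $u$ to a sequence $x$ of length $m-1$ multiplies its weight by $\mu_u(x)/m$. By symmetry among the $m$ positions,
$$\mathbb E[N_u\,g(X)]=\mathbb E[\mu_u(X)\,g(X,u)]$$
for every nonnegative symmetric function $g$ of a sequence. Taking $g=1$ gives the first identity in (2), since $\lambda_v\,\partial\log Z/\partial\lambda_v=\mathbb EN_v$. Taking $g=\mu_v$ gives the second.

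Differentiating the weight of a sequence of length $m$ with respect to $\phi_{uv}$ selects two positions holding $u$ and $v$, and removes the factor between them. What remains is $\mu_u(x)\mu_v(x)/(m(m-1))$ times the weight of the sequence $x$ formed by the other entries. There are $m(m-1)$ ways to place $u$ and $v$ if $u\ne v$, and half as many if $u=v$. This proves (3). ∎

Define a decreasing, continuously differentiable function on $[0,1]$ by
$$\kappa(t)=\int_t^1\frac{ds}{\max(s,\varepsilon)}.$$
Then
$$\kappa(t)=-\log t\ \text{ for }t\ge\varepsilon,\qquad \beta-1\le\kappa(t)\le\kappa(0)=\beta\ \text{ for }t\le\varepsilon. \tag{4}$$
Write $\kappa_{uv}=\kappa(\phi_{uv})$. For $w\in[0,\infty)^V$ with $w_v=0$ whenever $\lambda_v=0$, put
$$F(\lambda,\phi,w)=\sum_vw_v\log\frac{e\lambda_v}{w_v}-\frac12\sum_{u,v}\kappa_{uv}w_uw_v .$$

**Proposition 7.** For all $\lambda\in[0,1]^V$, all admissible $\phi$, and all such $w$,
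$$\log Z(\lambda,\phi)\ge F(\lambda,\phi,w).$$

To deduce Theorem 5, take $\phi=0$ on edges and $\phi=1$ elsewhere. The sequences of positive weight are those whose set of entries is independent. Hence $Z=\sum_I\prod_{v\in I}(e^{\lambda_v}-1)$, and $F$ is the right side of Theorem 5.

The rest of this section proves Proposition 7.

### 2.2 An extremal counterexample

Let $\Psi=\log Z-F$. For $w_v>0$,
$$\frac{\partial F}{\partial w_v}=\log\frac{\lambda_v}{w_v}-c_v,\qquad\text{where }\ c_v=\sum_u\kappa_{uv}w_u\ge0 .$$
So replacing each $w_v$ by $\min(w_v,\lambda_v)$ does not decrease $F$. The triples with $w\le\lambda$ form a compact set. The function $\Psi$ is continuous on this set; continuity at $\lambda_v=0$ follows from $0\le w_v\log(e\lambda_v/w_v)\le\lambda_v$. Therefore $\Psi$ attains its minimum over all allowed triples.

Suppose for a contradiction that this minimum is negative, and fix a minimizer $(\lambda,\phi,w)$. Delete all vertices with $\lambda_v=0$. The hypotheses on $G$ still hold, and the restricted triple is a minimizer for the remaining graph. That graph has at least one vertex, since otherwise $\Psi=0$. So we may assume that every $\lambda_v$ is positive.

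Since $\partial F/\partial w_v\to+\infty$ as $w_v\downarrow0$, every $w_v$ is positive. Stationarity in $w_v$ gives
$$w_v=\lambda_ve^{-c_v}. \tag{5}$$

We are allowed to decrease $\lambda_v$, so $\partial\Psi/\partial\lambda_v\le0$. By (2),
$$\mathbb E\mu_v\le w_v. \tag{6}$$

By (3), the derivative $\partial\Psi/\partial\phi_{uv}$ is a positive multiple of
$$\mathbb E[\mu_u\mu_v]-\frac{w_uw_v}{\max(\phi_{uv},\varepsilon)}.$$
Call a pair $(u,v)$ *strong* if $\phi_{uv}<\varepsilon$. Every strong pair is an edge of $G$. For a strong pair we are allowed to increase $\phi_{uv}$, so
$$\mathbb E[\mu_u\mu_v]\ge w_uw_v/\varepsilon\qquad\text{if $(u,v)$ is strong.} \tag{7}$$
For a non-adjacent pair with $\phi_{uv}>1/2$ we are allowed to decrease $\phi_{uv}$, so
$$\mathbb E[\mu_u\mu_v]\le2w_uw_v\qquad\text{if $uv\notin E$ and $\phi_{uv}>1/2$.} \tag{8}$$

Let $S_v=\{u:(u,v)\text{ is strong}\}$, so that $|S_v|\le\Delta$. Put $b_{uv}=\kappa_{uv}/\beta\in[0,1]$. By (4), $b_{uv}\ge3/4$ for every strong pair.

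### 2.3 Strong pairs exist

**Claim A.** Some pair is strong.

*Proof.* Suppose not. Then $\kappa_{uv}=-\log\phi_{uv}$ for all $u,v$.

Let $W=w(V)$. Let $Y$ be a random sequence whose length is Poisson with mean $W$ and whose entries are independent with law $w/W$. Then
$$Z=e^W\,\mathbb E\Big[\prod_i\frac{\lambda_{Y_i}}{w_{Y_i}}\prod_{i<j}\phi_{Y_iY_j}\Big].$$
The expected number of pairs $i<j$ is $W^2/2$. Jensen's inequality therefore gives
$$\log Z\ge W+\sum_vw_v\log\frac{\lambda_v}{w_v}+\frac12\sum_{u,v}w_uw_v\log\phi_{uv}=F.$$
This contradicts $\Psi<0$. ∎

### 2.4 Strong neighbourhoods are dense

**Claim B.** For every vertex $v$,
$$\sum_{x,y\in S_v}b_{xy}w_xw_y\ge w(S_v).$$
In particular, $w(S_v)\ge1$ whenever $S_v\ne\emptyset$.

*Proof.* Write $S=S_v$ and $Q=\sum_{x,y\in S}\kappa_{xy}w_xw_y$. Define $\lambda'_u=\lambda_u\phi_{uv}$. By the definition of $\mu_v$,
$$\mathbb E\mu_v=\lambda_v\,Z(\lambda',\phi)/Z(\lambda,\phi).$$
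Hence (5) and (6) give
$$\log Z(\lambda',\phi)-\log Z(\lambda,\phi)\le-c_v. \tag{9}$$

Let $w'$ equal $w$ outside $S$ and $0$ on $S$. For $u\notin S$ we have $\lambda'_u>0$ and $\log\phi_{uv}=-\kappa_{uv}$. In particular, $(\lambda',\phi,w')$ is an allowed triple.

Pass from $(\lambda,w)$ to $(\lambda',w')$. By (5), the first sum in $F$ changes by
$$-\sum_{u\in S}w_u(1+c_u)-\sum_{u\notin S}\kappa_{uv}w_u .$$
The quadratic part of $F$ changes by $\sum_{u\in S}w_uc_u-Q/2$. Thus
$$F(\lambda',\phi,w')-F(\lambda,\phi,w)=-w(S)-\sum_{u\notin S}\kappa_{uv}w_u-\frac Q2. \tag{10}$$

By minimality of $\Psi$, the left side of (10) is at most the left side of (9). Rearranging and using (4),
$$\frac Q2\ge\sum_{u\in S}\kappa_{uv}w_u-w(S)\ge(\beta-2)\,w(S)\ge\frac\beta2\,w(S).$$
This is the first assertion. The second follows because $b_{xy}\le1$. ∎

### 2.5 Strong pairs have no dense spots

We first bound the contribution of the non-adjacent pairs that (8) does not cover. Let
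$$P_v=\{u:\ uv\notin E,\ \phi_{uv}=1/2\}.$$

**Claim C.** For every vertex $v$,
$$\sum_{u\in P_v}\mathbb E[\mu_u\mu_v]\le(3c_v+2)\,w_v .$$

*Proof.* Let $N=\sum_{u\in P_v}N_u$. By (2), the left side equals $2\,\mathbb E[N\mu_v]$. Also $\mu_v\le\lambda_v2^{-N}$.

Put $h=c_v/\log2$, so that $\lambda_v2^{-h}=w_v$ by (5). Since $t2^{-t}\le1$ for $t\ge0$,
$$N\mu_v\le h\mu_v+\max(N-h,0)\,\lambda_v2^{-N}\le h\mu_v+w_v .$$
Take expectations, and use (6) and $2/\log2<3$. ∎

**Claim D.** Let $f\in[0,1]^V$ be supported on $\{v:c_v\le D\}$, and let $a=\sum_vf_vw_v$. Then
$$\sum_{(u,v)\text{ strong}}f_uf_vw_uw_v\le\varepsilon r\,(2a^2+4Da).$$

*Proof.* Apply (7), and then apply (1) to the random vector $z_v=f_v\mu_v$. This gives
$$\sum_{(u,v)\text{ strong}}f_uf_vw_uw_v\le\varepsilon\,\mathbb E\Big[\Big(\sum_vf_v\mu_v\Big)^2\Big]\le\varepsilon r\sum_{(u,v):\,uv\notin E}f_uf_v\,\mathbb E[\mu_u\mu_v].$$
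By (8), the pairs with $\phi_{uv}>1/2$ contribute at most $2a^2$ to the last sum. By Claim C and $f_u\le1$, the pairs with $\phi_{uv}=1/2$ contribute at most
$$\sum_vf_v(3c_v+2)w_v\le(3D+2)a\le4Da.\qquad∎$$

### 2.6 The contradiction

Let
$$U=\{v:\ S_v\ne\emptyset\text{ and }c_v\le D\}.$$
Suppose $x\in S_v\setminus U$. Then $v\in S_x$, so $S_x\neq\emptyset$, and hence $c_x>D$. By (5), $w_x\le e^{-D}=1/(4\Delta)$. Consequently
$$w(S_v\setminus U)\le1/4\qquad\text{for every }v. \tag{11}$$
By Claims A and B, some vertex $v$ has $w(S_v)\ge1$. So (11) shows that $w(U)>0$.

Consider the weighted triangle count
$$T=\sum_{v\in U}w_v\sum_{x,y\in S_v\cap U}b_{xy}w_xw_y .$$

*Lower bound.* Let $v\in U$. By Claim B and (11), the inner sum is at least
$$w(S_v)-2\,w(S_v\setminus U)\,w(S_v)\ge\tfrac12w(S_v)\ge\tfrac12 .$$
Thus $T\ge\frac12w(U)$.

*Upper bound.* Since $b_{xv}\ge3/4$ whenever $x\in S_v$,
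$$T\le\frac43\sum_{x\in U}w_x\sum_{\substack{v,y\in U\\(v,y)\text{ strong}}}b_{xv}b_{xy}w_vw_y .$$
For each $x\in U$, apply Claim D with $f_u=b_{xu}$ for $u\in U$ and $f_u=0$ otherwise. Here $a\le c_x/\beta\le D/4$, so the inner sum is at most $\frac98\varepsilon rD^2$. Therefore
$$T\le\frac32\,\varepsilon rD^2\,w(U)=\frac{3e}{20}\,w(U)<\frac12\,w(U).$$

The two bounds contradict each other. This proves Proposition 7, and with it Theorem 5. ∎

## 3. Proof of Theorem 1

Take $\lambda_v=\log2$ and $w_v=t>0$ for all $v$ in Theorem 5. This gives
$$\log i(G)\ge|V|\,t\log\frac{e\log2}{t}-\beta|E|\,t^2. \tag{12}$$

Suppose $G$ has $n$ vertices and average degree at most $d$. Turán's theorem gives $\alpha=\alpha(G)\ge n/(d+1)$, and hence
$$i(G)\le\sum_{j\le\alpha}\binom nj\le\Big(\frac{en}{\alpha}\Big)^\alpha\le\big(e(d+1)\big)^\alpha. \tag{13}$$

Now let $G$ be as in Theorem 1, with $d\ge3$. Delete the vertices of degree greater than $d^2$. The remaining graph has at least $(1-1/d)n$ vertices and at most $dn/2$ edges. Apply (12) to it with
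$$\beta=\beta(r,d^2)=\log r+2\log\log d+O(1),\qquad t=\frac{\log d}{\beta d}.$$
Since $e\beta\log2>1$, we obtain
$$\log i(G)\ge nt\Big[\Big(1-\frac1d\Big)(\log d-\log\log d)-\frac12\log d\Big]=\Big(\frac12-o(1)\Big)\frac{n\log^2d}{\beta d}.$$
This is the first assertion of Theorem 1. The second follows from (13). ∎

For the applications we need a version without error terms.

**Corollary 8.** Let $r\ge3$ and $\Delta\ge2$. Every $K_r$-free graph $G$ with $n$ vertices and maximum degree at most $\Delta$ satisfies
$$\alpha(G)\ge\frac{n\log\Delta}{3\,\beta(r,\Delta)\,\Delta}.$$

*Proof.* Put $x=\log\Delta$ and $t=x/(\beta\Delta)$. By (12),
$$\log i(G)\ge nt\Big(\frac x2-\log x+\log(e\beta\log2)\Big).$$
We have $\log x\le x/6+\log6-1$ and $\beta>4$. So the expression in brackets is at least
$$\frac x3+\log\frac{4e^2\log2}{6}\ \ge\ \frac x3+1\ \ge\ \frac13\log\big(e(\Delta+1)\big).$$
Now (13) gives $\alpha(G)\ge nt/3$. ∎

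## 4. Proof of Theorem 2

The lower bounds follow from Theorem 1, together with Turán's theorem for bounded $d$. It remains to give the constructions.

**(a)** Let $q=(r-1)/(4\log d)$. In the given range, $\log q=(1-o(1))\log r$. Let $H$ be the random graph on $d$ vertices in which each pair is an edge independently with probability $1-1/q$.

The expected number of copies of $K_r$ in $H$ is at most
$$d^r\exp\Big(-\binom r2\Big/q\Big)=d^{-r}.$$
Maximizing $j\log d-\binom j2\log q$ over real $j$ gives
$$\mathbb E\,i(H)\le\sum_{j\ge0}\frac{d^jq^{-\binom j2}}{j!}\le\exp\Big(1+\frac{(\log d+\frac12\log q)^2}{2\log q}\Big).$$
By Markov's inequality, some outcome is $K_r$-free and has at most $2\,\mathbb E\,i(H)$ independent sets. This graph has $d$ vertices, has average degree less than $d$, and satisfies
$$\log i(H)\le\Big(\frac12+o(1)\Big)\frac{\log^2d}{\log r}.$$

**(b)** We place a random complete $(r-1)$-partite graph on each line of a grid. Placing random multipartite graphs on the lines of a geometry is a familiar device in Ramsey theory; see, for example, [13]. Put
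$$q=r-1,\qquad m=\Big\lceil\frac{2\log(2d)}{\log q}\Big\rceil,\qquad s=\Big\lfloor\frac dm\Big\rfloor+1 .$$
Then $m\ge2$ and $d/m<s\le d$.

The vertex set is $[s]^m$. For each vertex $x$ and each $j\in[m]$, choose a label $\sigma_j(x)\in[q]$ uniformly and independently. Join $x$ and $y$ if they differ in exactly one coordinate, say $j$, and $\sigma_j(x)\ne\sigma_j(y)$.

The maximum degree is at most $m(s-1)\le d$. Every clique lies on one axis-parallel line, and its vertices have distinct labels in that direction. So the graph is $K_r$-free.

There are $L=s^{m-1}$ lines in each direction. Fix a set $I$ of $2L$ vertices. If $I$ is independent, then for each $j$ the label $\sigma_j$ is constant on the intersection of $I$ with each line in direction $j$. If $I$ meets $L_j\le L$ such lines, this event has probability
$$q^{-(2L-L_j)}\le q^{-L}.$$
These events are independent for different $j$. Hence the expected number of independent sets of size $2L$ is at most
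$$\binom{sL}{2L}q^{-mL}\le\Big(\frac{es}2\Big)^{2L}(2d)^{-2L}<1 .$$
Some outcome therefore has independence ratio less than $2L/(sL)=2/s<2m/d$. ∎

## 5. Proof of Theorem 3

Put
$$M=\log(\ell\log k),\qquad \theta=\frac{45M}{\log k}.$$
Since $(3\log3)^2>10$, we have $2M>\log10$.

If $\theta\ge1$, the theorem follows from the Erdős–Szekeres bound. So assume $\theta<1$, and define
$$B_j=\theta^{\,j-2}\frac{k^{j-1}}{(j-1)!}.$$
Since $k^{\ell-1}/(\ell-1)!\le\binom{k+\ell-2}{\ell-1}$, it suffices to prove that $R(j,k)\le B_j$ for $2\le j\le\ell$. We use induction on $j$. The base case is $R(2,k)=k=B_2$.

Let $3\le j\le\ell$, and put $\Delta=B_{j-1}$. By induction, $\Delta\ge R(j-1,k)\ge k$. Since $1/\log k\le\theta<1$,
$$\Big(\frac{k}{\ell\log k}\Big)^{j-2}\le\Delta\le k^{j-2}.$$
The lower bound and $M<\frac1{45}\log k$ give
$$\log\Delta\ge(j-2)(\log k-M)\ge\frac{j-1}3\log k .$$
The upper bound gives $\log(4\Delta)\le\ell\log k$. Hence
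$$\beta:=\beta(j,\Delta)\le\log10+3M\le5M .$$

Take a $K_j$-free graph on $R(j,k)-1$ vertices with independence number at most $k-1$. Each neighbourhood is $K_{j-1}$-free, so the maximum degree is less than $R(j-1,k)\le\Delta$. Corollary 8 now yields
$$R(j,k)\le1+(k-1)\frac{3\beta\Delta}{\log\Delta}\le\frac{3\beta k\Delta}{\log\Delta}\le\frac{45M}{\log k}\cdot\frac{k}{j-1}\,B_{j-1}=B_j .\qquad∎$$

## 6. Proof of Theorem 4

We follow the reduction in [6]. The number $\vartheta(G)$ is the maximum of $\sum_v\|z_v\|^2$ over all choices of a unit vector $z_0$ and vectors $(z_v)_{v\in V}$ such that
$$\langle z_0,z_v\rangle=\|z_v\|^2\ \text{ for }v\in V,\qquad\langle z_u,z_v\rangle=0\ \text{ for }uv\in E.$$
Fix an optimal solution, and put $x_v=\|z_v\|^2$.

If $C$ is a clique, then $z=\sum_{v\in C}z_v$ satisfies
$$\|z\|^2=\sum_{v\in C}x_v=\langle z_0,z\rangle\le\|z\|.$$
So $\sum_{v\in C}x_v\le1$. In particular, $x_v\le1$ for every $v$.

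We use Halperin's rounding theorem [16], in the form stated in [6, §2]: for $\eta\in[0,\frac12]$,
$$\alpha(G)=\Omega\Big(\frac{\Delta^{2\eta}}{\Delta\sqrt{\log\Delta}}\;\big|\{v:x_v\ge\eta\}\big|\Big).$$
Take $\eta=2\log\log\Delta/\log\Delta$, and split the vertices into three classes.

1. **Vertices with $x_v\ge\eta$.** By Halperin's theorem there are $O(\alpha(G)\Delta/\log^{7/2}\Delta)$ of them. Each contributes at most $1$ to $\vartheta(G)$.

2. **Vertices with $x_v\le\log^{-2}\Delta$.** Since $|V|\le(\Delta+1)\alpha(G)$, these contribute at most $\alpha(G)(\Delta+1)/\log^2\Delta$ in total.

3. **The remaining vertices.** These induce a graph of clique number at most $\log^2\Delta$. By Corollary 8 there are $O(\alpha(G)\Delta\log\log\Delta/\log\Delta)$ of them. Each contributes at most $\eta$.

Adding the three contributions proves the theorem. ∎

## References

1. M. Ajtai, P. Erdős, J. Komlós and E. Szemerédi, On Turán's theorem for sparse graphs, *Combinatorica* 1 (1981).
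2. M. Ajtai, J. Komlós and E. Szemerédi, A note on Ramsey numbers, *J. Combin. Theory Ser. A* 29 (1980).
3. N. Alon, Independence numbers of locally sparse graphs and a Ramsey type problem, *Random Structures Algorithms* 9 (1996).
4. P. Austrin, S. Khot and M. Safra, Inapproximability of vertex cover and independent set in bounded degree graphs, *Theory Comput.* 7 (2011).
5. N. Bansal, Approximating independent sets in sparse graphs, *Proc. SODA* (2015).
6. N. Bansal, A. Gupta and G. Guruganesh, On the Lovász theta function for independent sets in sparse graphs, *SIAM J. Comput.* 47 (2018); arXiv:1504.04767.
7. P. Buys, J. van den Heuvel and R. J. Kang, Triangle-free graphs with the fewest independent sets, arXiv:2503.10002.
8. M. Campos, S. Griffiths, R. Morris and J. Sahasrabudhe, An exponential improvement for diagonal Ramsey, arXiv:2303.09521.
9. J. Cooper, K. Dutta and D. Mubayi, Counting independent sets in hypergraphs, *Combin. Probab. Comput.* 23 (2014).
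10. E. Davies, Random independent sets and local sparsity, arXiv:2609.04654.
11. E. Davies, A. Dhawan, A. Methuku, H. Nguyen and J. Seo, Fractional colorings of $K_r$-free graphs with local demands, arXiv:2611.04297.
12. E. Davies, M. Jenssen, W. Perkins and B. Roberts, On the average size of independent sets in triangle-free graphs, *Proc. Amer. Math. Soc.* 146 (2018).
13. A. Dudek and V. Rödl, On $K_s$-free subgraphs in $K_{s+k}$-free graphs and vertex Folkman numbers, *Combinatorica* 31 (2011).
14. P. Erdős and G. Szekeres, A combinatorial problem in geometry, *Compos. Math.* 2 (1935).
15. P. Gupta, N. Ndiaye, S. Norin and L. Wei, Optimizing the CGMS upper bound on Ramsey numbers, arXiv:2407.19026.
16. E. Halperin, Improved approximation algorithms for the vertex cover problem in graphs and hypergraphs, *SIAM J. Comput.* 31 (2002).
17. A. Martinsson and R. Steiner, Random independent sets in triangle-free graphs, *Forum Math. Sigma* (2025).
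18. R. Morris, Some recent results in Ramsey theory, arXiv:2601.05221.
19. T. S. Motzkin and E. G. Straus, Maxima for graphs and a new proof of a theorem of Turán, *Canad. J. Math.* 17 (1965).
20. X. X. Nguyen and H. Zessin, Integral and differential characterizations of the Gibbs process, *Math. Nachr.* 88 (1979).
21. OpenAI, A logarithmic independence bound for clique-free graphs, preprint (2026).
22. J. B. Shearer, A note on the independence number of triangle-free graphs, *Discrete Math.* 46 (1983).
23. J. B. Shearer, On the independence number of sparse graphs, *Random Structures Algorithms* 7 (1995).
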